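\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\title{The commensurability problem for fully residually free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newenvironment{pf}{\noindent{\it Proof.}}{\hfill$\square$\par\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\hZ}{\widehat{Z}}

\begin{document}

\maketitle

\begin{abstract}
We give a necessary and sufficient condition for two finitely generated fully residually free groups (limit groups) to have isomorphic subgroups of finite index, together with an algorithm that tests it. Thus the commensurability problem is decidable for limit groups. No restriction is placed on their abelian subgroups or JSJ decompositions.
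\end{abstract}

\tableofcontents

\section{Introduction}

A group is {\it fully residually free} if each of its finite subsets is mapped injectively by some homomorphism to a free group. The finitely generated ones are Sela's {\it limit groups} \cite{Se}. By a theorem of Kharlampovich and Myasnikov \cite{KM}, they are exactly the finitely generated subgroups of Lyndon's group $F^{\Z[t]}$.

Much about these groups can be computed. Membership in finitely generated subgroups is decidable and their intersections are computable \cite{KMRS}. The isomorphism problem was solved in \cite{BKM}; see also \cite{DG}. Nikolaev and Serbin \cite{NS} showed how to decide whether a subgroup has finite index and how to compute its commensurator. One can therefore tell whether two subgroups of a given limit group are commensurable inside it. The abstract version of this question asks whether two limit groups have {\it isomorphic} subgroups of finite index; from now on this is what {\it commensurable} means. A positive answer can be confirmed by a search. The difficulty is to confirm a negative one.

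Earlier work on the abstract question concerns special families, some of which extend beyond limit groups. Whyte \cite{Wh} found that ratios of Euler characteristics obstruct the commensurability of free products. Stark \cite{St} and Dani, Stark and Thomas \cite{DST} classified certain amalgams of surfaces, with restrictions on the JSJ graph. When the JSJ decomposition has no quadratically hanging vertices, quasi-isometry implies commensurability for graphs of closed surface groups (Taam and Touikan \cite{TT}) and for graphs of virtually free groups (Shepherd and Woodhouse \cite{SW}), under suitable hyperbolicity assumptions. A general limit group has quadratically hanging vertices, abelian vertices of any rank, and rigid vertex groups which are complicated limit groups themselves. We know of no published algorithm even for hyperbolic limit groups.

Here we prove that {\it commensurability is decidable for all limit groups} (Theorem \ref{th:main}). The algorithm comes from a classification. Apart from abelian and surface groups, two one-ended limit groups are commensurable exactly when their JSJ edge groups are related by a finite groupoid of rational linear maps, each of which extends to both adjacent vertex groups (Theorem \ref{th:criterion}). Free products are then classified by ratios of Euler characteristics (Proposition \ref{pr:free}).

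Most of the work concerns rigid vertices. In Section \ref{sec:rigid} we show that all commensurations of a rigid vertex group preserve one graph from a computable finite list. This builds on the minimal cuts used by Cashen and Macura \cite{CM} for free groups. In Section \ref{sec:lattices} we show that isomorphisms of such graphs give back commensurations, with prescribed statistics on the edge groups. This is a theorem in the tradition of Leighton \cite{Le}. The use of Haar measure to solve the gluing equations is due to Woodhouse \cite{Wo}, and one step resembles Haglund's removal of holonomy along walls \cite{Hag}. Section \ref{sec:criteria} assembles the pieces. The form of our criterion is close to the bisimilarity of Behrstock and Neumann \cite{BN}.

\section{Preliminaries}

A {\it commensuration} $G\to G'$ is an isomorphism between finite index subgroups of $G$ and $G'$. An action on a set or a graph is {\it cofinite} if it has finitely many orbits. A subset is {\it $C$-finite} if it lies in finitely many orbits of the group $C$.

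\subsection{Limit groups}

Limit groups are torsion-free and finitely presented, and their abelian subgroups are finitely generated. Maximal abelian subgroups, which we call {\it flats}, are malnormal, and the non-cyclic ones form finitely many conjugacy classes \cite{KM,Se}. A non-abelian limit group has $\chi<0$ \cite{Ko}. A {\it peripheral family} is a union of finitely many conjugacy classes of flats which includes all non-cyclic flats. We use the following facts about a limit group $G$.

\begin{enumerate}
\item[(L1)] Finitely generated subgroups are separable and are virtual retracts \cite{Wil}. Hence they are undistorted, with constants that can be computed by searching for a retraction.

\item[(L2)] Membership in finitely generated subgroups is decidable, and their presentations and intersections are computable \cite{KMRS,GW}. Finite systems of equations and inequations with constants are decidable \cite{Da2}.

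\item[(L3)] If $A_1,\dots,A_k$ are pairwise non-conjugate flats, there is $M\ge1$ such that for any finite index subgroups $B_i\le MA_i$, some finite index normal subgroup of $G$ meets each $A_i$ in $B_i$. This is a consequence of Wise's special quotient theorem \cite{Wis}; see \cite{Sh}, where it is expressed by saying that $G$ commands the $A_i$.

\item[(L4)] $G$ is hyperbolic relative to any peripheral family $\cP$ \cite{Da1}. Hence a cofinite $G$-graph with vertex set $\cP$ is {\it fine}: each edge lies on finitely many circuits of any given length \cite{Bow}.

\item[(L5)] The closest point projection $\pi_F$ onto a peripheral coset $F$ is coarsely well defined and coarsely Lipschitz. The other peripheral cosets have uniformly bounded projections. If $\pi_F(x)$ and $\pi_F(y)$ are far apart, then every quasi-geodesic from $x$ to $y$ with given constants passes uniformly close to both \cite{Si}.
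\end{enumerate}

Two consequences of (L5) will be needed. First, the ball of radius $d(o,F)$ about a point $o$ has uniformly bounded projection. Indeed, if $\pi_F(y)$ is far from $\pi_F(o)$, a geodesic from $o$ to $y$ passes near both and is longer than $d(o,F)$. Second, let $A$ be a flat and $B\le G$ a finitely generated subgroup. Then the projection of $B$ onto $A\cap B$, in the word metric of $B$, is boundedly close to $\pi_A$. Indeed, a shortest path in $B$ to $A\cap B$ is a quasi-geodesic of $G$ which comes near $A$ only near its end.

\subsection{Splittings}

Actions on trees have no inversions. A non-trivial minimal $G$-tree is {\it free} if its edge stabilizers are trivial. It is {\it bipartite} if its edge stabilizers are non-trivial, every edge joins a vertex with non-abelian stabilizer to an {\it abelian vertex} whose stabilizer is a flat, and distinct abelian vertices have distinct stabilizers. In a bipartite tree the stabilizers of the edges at a non-abelian vertex $v$ are distinct flats of $G_v$.

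Let $G$ be one-ended and non-abelian. Its {\it JSJ tree} $T$ is the canonical tree of cylinders for abelian splittings relative to the non-cyclic flats \cite{GL}. It is a point or a bipartite tree. Like the Grushko decomposition, it is computable \cite{DG,DT}. It depends only on the topology of the Bowditch boundary, and its abelian vertices correspond to cut points and certain cut pairs \cite{HH}. So finite index subgroups have the same JSJ tree, and commensurations and quasi-isometries induce isomorphisms of JSJ trees. (Quasi-isometries preserve the cosets of non-cyclic flats by \cite{DS}.) A non-abelian vertex $v$ is of one of two kinds.
\begin{itemize}
\item A {\it surface vertex}: $G_v=\pi_1S$ for a compact hyperbolic surface $S$, and the stabilizers of the edges at $v$ are the boundary subgroups. We include pairs of pants.
\item A {\it rigid vertex}: no finite index subgroup of $G_v$ splits over an abelian subgroup, possibly trivial, relative to the incident edge groups and the non-cyclic flats.
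\end{itemize}
Indeed, if such a splitting exists, then by (L1) the vertex is quadratically hanging for a finite index subgroup of $G$. A torsion-free pair which is virtually a surface pair is a surface pair \cite{EM}.

The {\it height} of $G$ is the least number of extensions of centralizers, starting from a free group, needed to obtain a group containing $G$. It is finite by \cite{KM}. The {\it complexity} of $G$ is the pair (height, rank), ordered lexicographically.

\begin{lemma}
\label{le:complexity}
Let $G$ be a non-abelian limit group. The non-abelian vertex groups of a free $G$-tree, or of a non-trivial JSJ tree, have smaller complexity than $G$. If $G$ is one-ended and its JSJ tree is a point, then $G$ is a closed surface group.
\end{lemma}
\begin{pf}
A proper free factor has smaller rank and no greater height. If $G$ is one-ended of height $n$, then $n\ge1$. The last extension of a centralizer gives a non-trivial abelian splitting of $G$, relative to the non-cyclic flats, whose non-abelian vertex groups have height less than $n$. Rigid vertex groups are elliptic in it. Groups of surfaces with boundary have height $0$.
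\end{pf}

\subsection{Periodic graphs}

The next lemma uses the harmonic realization of a periodic graph, as in \cite{KoS}.

\begin{lemma}
\label{le:harmonic}
Let $A\cong\Z^n$ act freely and cofinitely on a connected graph $X$. There is a computable equivariant harmonic map $\eta:X\to A\otimes\Q$. If $(A',X',\eta')$ is another such triple and $h:X\to X'$ is an isomorphism, then $\eta'h=\alpha\eta+b$ for a unique linear isomorphism $\alpha$ and vector $b$. The {\em linear part} $\alpha$ lies in a computable finite set, and it is determined by the restriction of $h$ to any ball of a computable radius.
\end{lemma}
\begin{pf}
The Laplacian of any equivariant map is $A$-invariant and sums to zero over $A\backslash X$. It can therefore be cancelled by adding an invariant function, found by rational linear algebra.

Bounded harmonic functions on $X$ are constant, by the classical Liouville property of periodic graphs. If $u$ is Lipschitz and harmonic, then $u(ax)-u(x)$ is therefore a constant $\alpha(a)$, additive in $a\in A$. Now $u-\alpha\eta$ is invariant and harmonic, hence constant. Apply this to $\eta'h$ and $\eta h^{-1}$. Finally, $\alpha$ carries the finite spanning set of edge vectors of $\eta$ onto that of $\eta'$.
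\end{pf}

If $h$ is equivariant for a commensuration $f:A\to A'$, its linear part is $f\otimes\Q$.

\subsection{Gluing finite actions}

\begin{lemma}
\label{le:glue}
Let $T$ be a free or bipartite $G$-tree. Suppose we have non-empty finite sets $\Sigma_v$ and $\Omega_e$, indexed by its vertices and edges, and maps $\Sigma_v\to\Omega_e$ for $v\in e$, all permuted by $G$ compatibly with its action on $T$. Suppose that for each edge $e=uv$ the uniform probability measures on $\Sigma_u$ and $\Sigma_v$ have the same image on $\Omega_e$. Then there are a non-empty finite $G$-set $\Sigma$ and an equivariant family of maps $\Sigma\to\Sigma_v$, each with fibers of constant size, such that the two composite maps to each $\Omega_e$ agree.
\end{lemma}
\begin{pf}
Suppose $T$ is bipartite. For an edge $e$ with abelian end $a$ put $B_e=G_e\cap NG_a$. If $N$ is sufficiently divisible, then $B_e$ acts trivially on the sets at both ends of $e$. Also every $G_v$ has a finite quotient whose kernel meets each incident $G_e$ in $B_e$: use $G_a/NG_a$ at abelian vertices and (L3) at the others. Replace $\Sigma_v$ by its product with this quotient. If $T$ is free, put $B_e=1$ and omit this step.

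By taking disjoint copies, give all $\Sigma_v$ the same size. For $e=uv$, the sets $\Sigma_u,\Sigma_v$ are now free $G_e/B_e$-sets with equally large fibers over each point of $\Omega_e$. So they are isomorphic as $G_e$-sets over $\Omega_e$. Use these isomorphisms to identify the sets along a maximal subtree of $G\backslash T$ and to define the action of the stable letters.
\end{pf}

\section{Rigid patterns}
\label{sec:rigid}

Our aim is to find a connected graph preserved by all commensurations of a rigid vertex group. It is built in stages, so the induction has to carry a partly built graph along.

A {\it pattern} on a non-abelian limit group $V$ consists of a peripheral family $\cP$ and a cofinite $V$-graph $Z$, possibly empty, whose vertices have trivial stabilizers and whose components have non-abelian stabilizers. The members of $\cP$ and the stabilizers of components are the {\it pattern subgroups}; they are finitely generated. The pattern is {\it rigid} if no finite index subgroup of $V$ splits over an abelian subgroup, possibly trivial, relative to the pattern subgroups. A {\it commensuration of patterns} is a commensuration matching the peripheral families, together with an equivariant isomorphism of the graphs. All patterns in this section are rigid.

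\subsection{Cuts of least weight}

Any non-empty free cofinite $V$-set carries a connected cofinite $V$-graph. The {\it coboundary} of a subset is the set of edges of this auxiliary graph which leave it. The following argument goes back to Scott \cite{Sc}.

\begin{lemma}
\label{le:wall}
Let $C\le V$ be trivial or cyclic. Let $c$ be a $C$-invariant subset of a free cofinite $V$-set, with $C$-finite coboundary. Suppose every pattern subgroup has an orbit which, up to a $C$-finite set, lies in $c$ or in its complement. Then $c$ or its complement is $C$-finite.
\end{lemma}
\begin{pf}
Suppose not. Enclose the coboundary in a connected, $C$-invariant, $C$-finite subgraph $N$. By (L1) there is a finite index subgroup $V_0\ge C$ with $gN\cap N=\emptyset$ for $g\in V_0-C$. The $V_0$-translates of $c$ are then nested. They are dual to a $V_0$-tree with one orbit of edges, in which the edge $e$ given by $c$ has stabilizer $C$. Our set maps equivariantly to this tree, and $c$ is the preimage of a half-tree at $e$.

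If $V_0$ fixed a vertex, any element moving a point of the half-tree not containing that vertex into the same half-tree would fix $e$. The preimage of this half-tree would be $C$-finite. So the action is non-trivial. If an element of a pattern subgroup were hyperbolic, we could conjugate it so that its axis contains $e$. Its orbits would then go arbitrarily far from $e$ on both sides, contrary to the hypothesis. So the pattern subgroups meet $V_0$ in elliptic subgroups, which contradicts rigidity.
\end{pf}

Suppose for the rest of this subsection that $V$ is freely decomposable. A {\it cut} is a subset of $V$ with finite coboundary, neither finite nor with finite complement, considered modulo finite sets. Cuts transfer to all non-empty free cofinite $V$-sets, and along commensurations. The {\it weight} of a cut $c$ is $a+3b$, where $a$ is the number of cyclic members of $\cP$ whose two ends $c$ separates, and $b$ is the least number of edges of $Z$ leaving a vertex set representing $c$ (so $b=0$ if $Z$ is empty). Commensurations of patterns preserve weight. Let $k$ be the least weight of a cut.

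\begin{lemma}
\label{le:three}
$k\ge3$.
\end{lemma}
\begin{pf}
Lemma \ref{le:wall} excludes $k=0$. Suppose a cut has weight $1$ or $2$, so that $b=0$. Form the $V_0$-tree of the preceding proof with $C=1$. If the cut separates the ends of two flats, use (L1) to make them non-conjugate under $V_0$. Then each flat whose ends are separated meets $V_0$ in a subgroup whose generator translates by exactly one edge. All pattern subgroups other than the $V_0$-conjugates of these flats meet $V_0$ in elliptic subgroups.

Thus $V_0=B*\langle t\rangle$, where $B$ is a vertex group and the non-elliptic pattern subgroups are represented by $\langle t\rangle$, or by $\langle t\rangle$ and $\langle tu\rangle$ with $1\ne u\in B$. In the first case $B*\langle t\rangle$ contradicts rigidity. In the second so does $B*_{\langle u\rangle}\langle u,t\rangle$, unless $B=\langle u\rangle$. But then $V_0$ is the group of a pair of pants, with all pattern subgroups in the boundary, and a finite cover splits along a curve.
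\end{pf}

\begin{lemma}
\label{le:cuts}
There are finitely many orbits of cuts of weight $k$, and they can be computed.
\end{lemma}
\begin{pf}
Let $T_0$ be a Grushko tree of $V$. Its vertex groups are trivial or one-ended; call the latter vertices {\it thick}. Any edge gives a computable upper bound for $k$. Form a graph $\hZ$ from $Z$ by tripling each edge and adding a disjoint copy of the axis of each member of $\cP$ which is hyperbolic in $T_0$.

Map $\hZ$ equivariantly to $T_0$, by the identity on these axes. After subdividing, the preimage of the midpoint of an edge $e$ is a finite set of vertices, the {\it strands} of $e$, each with one neighbor on either side of $e$. Every edge has a strand, since $k>0$. Let $\hZ_v$ be the part of $\hZ$ over the closed half-edges at $v$.

A {\it coloring} is a function from the vertices of $\hZ$ to $\Z/2$ whose support has finite coboundary. Its weight is the number of bichromatic edges of $\hZ$. The weight of a cut is the least weight of a coloring representing it. A non-zero coloring with finite support has weight at least $2$, so only constants have weight less than $2$. At a thick vertex $v$, a coloring has a {\it default color}, taken at all but finitely many vertices of $\hZ_v$. Call an edge of $T_0$ {\it mixed} if its strands take both colors.

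Represent a cut of weight $k$ by a coloring $\xi$ of weight $k$ with as few mixed edges as possible. We show that $\xi$ belongs, up to translation, to a computable finite list. Comparing the weights of the listed colorings which represent cuts then proves the lemma.

\smallskip
{\it Step 1.} The coloring $\xi$ is not a sum of two non-constant colorings with disjoint sets of bichromatic edges, since one of them would give a cut of smaller weight. In particular, $\xi$ is constant on one side of each unmixed edge. So the vertices $v$ for which $\xi$ is not constant on $\hZ_v$ form a finite subtree $\tau$, whose edges are the mixed edges. The restrictions of $\xi$ to these $\hZ_v$ determine $\xi$.

\smallskip
{\it Step 2: the diameter of $\tau$ is bounded.} There are finitely many orbits of oriented edges with colored strands, and only $k$ bichromatic edges. So if $\tau$ contains a path longer than a computable bound, it contains coherently oriented edges $e\ne ge$, with correspondingly colored strands, such that no bichromatic edge lies over the component of $T_0$ between their midpoints. Repeat the coloring of this part periodically under $g$. The result $\xi'$ has no bichromatic edges, takes both colors on the strands of $e$, and has $\langle g\rangle$-finite coboundary.

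Lemma \ref{le:wall} applies to $\xi'$: the components of $\hZ$ are monochromatic, and the remaining pattern subgroups fix thick vertices, which have default colors. So one color class, say that of $1$, is $\langle g\rangle$-finite. It is a union of components, so it is the axis of the flat containing $g$. Thus exactly one strand of $e$ has color $1$.

Let $\xi_1,\xi_2$ agree with $\xi$ on the two sides of $e$ respectively, and vanish on the other side and on the strands. If $k_1,k_2$ count the bichromatic edges of $\xi$ on the two sides, then $\xi_i$ has weight at most $k_i+1$. If both represent cuts, then $2k\le k+2$, contrary to Lemma \ref{le:three}. Otherwise one of them, say $\xi_1$, has finite support. Then $k_1\ge1$, since $k_1=0$ would make $\xi_1$ non-zero of weight at most $1$. So $\xi_2$ represents the original cut with weight at most $k$ and fewer mixed edges, a contradiction.

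\smallskip
{\it Step 3: thick vertices.} Let $v\in\tau$ be thick, with default color $0$, say. Let $\Sigma$ be the finite support of $\xi$ in $\hZ_v$. It contains a strand of each edge of $\tau$ at $v$. Call two vertices close if they are adjacent in $\hZ_v$ or are strands of one edge. By Step 1, $\Sigma$ is connected under this relation. It therefore suffices to bound $|\Sigma|$.

For an edge $e$ at $v$, consider the sets of strands whose indicator functions extend to colorings of the far side of $e$ without bichromatic edges there. They form a Boolean algebra. Obtain $\hZ_v^+$ from $\hZ_v$ by joining any two strands in the same atom. At most $k$ edges at $v$ have a bichromatic edge of $\xi$ beyond them. Hence the number $b$ of edges of $\hZ_v^+$ leaving $\Sigma$ has a computable bound.

We claim that no component of $\hZ_v^+$ has trivial or cyclic stabilizer $C$. Otherwise color it by $1$ and the rest of $\hZ_v$ by $0$. Extend this $C$-equivariantly beyond the edges at $v$ without bichromatic edges, using the constant $0$ wherever possible. By Lemma \ref{le:wall}, the class of color $1$ is a $C$-finite union of components of $\hZ$. This is impossible, because $C$ is elliptic, while the stabilizer of a component is non-abelian or contains a hyperbolic element.

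So the stabilizer $Q$ of each component of $\hZ_v^+$ contains non-trivial $g,h$ with $\langle g\rangle\cap\langle h\rangle=1$. Partition the component into sets $q\langle g\rangle y$, where $q\in Q$ and $y$ ranges over orbit representatives. Each such set that meets $\Sigma$ also leaves it, near one of the $b$ edges. So at most $Db$ of these sets meet $\Sigma$, for a constant $D$. The same holds for $h$, and sets of the two kinds share at most one point. Hence $|\Sigma|\le(Db)^2$.

We need not know the atoms in order to bound $D$. There are finitely many invariant ways to partition the strands of the oriented edges. Compute $D$ for each way that satisfies the claim, and take the maximum.
\end{pf}

\begin{prop}
\label{pr:tree}
From a rigid pattern on a freely decomposable group $V$ one can compute a free $V$-tree, in such a way that commensurations of patterns induce equivariant isomorphisms of the trees.
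\end{prop}
\begin{pf}
We use the corner argument of Dunwoody and Kr\"on \cite{DK}. Write $c^*$ for the complement of $c$. Two cuts {\it cross} if all four of their corners are infinite. Cuts with distant coboundaries do not cross. So by Lemma \ref{le:cuts} a cut $c$ of weight $k$ crosses a finite, computable number $n(c)$ of cuts of weight $k$.

Suppose cuts $c,d$ of weight $k$ cross. By submodularity $c\cap d$ and $c^*\cap d^*$ have weight $k$. A cut crossing one of these corners crosses $c$ or $d$, and a cut crossing both crosses $c$ and $d$. Since $d$ crosses $c$ and neither corner,
$$n(c\cap d)+n(c^*\cap d^*)<n(c)+n(d).$$
Thus the cuts of weight $k$ which minimize $n$ are nested. They form finitely many orbits, so only finitely many lie between any two. They are therefore the oriented edges of a tree, whose half-trees define these cuts \cite{Du}. As $V$ is torsion-free and not two-ended, cuts have trivial stabilizers. The tree can be found by enumerating the free splittings of $V$.
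\end{pf}

\subsection{Where a component crosses an edge}

Let $T$ be the tree of Proposition \ref{pr:tree} if $V$ is freely decomposable, and the JSJ tree otherwise. We denote a commensuration of patterns, and the maps it induces on $Z$ and $T$, by $\phi$.

Let $Y$ be a component of $Z$ whose stabilizer $Q$ is not elliptic in $T$, and let $T_Y$ be the minimal subtree of $Q$. The action on $T_Y$ is irreducible, since $Q$ is non-abelian and edge groups are abelian. Choose maps $p$ from the vertices of $Y$ to those of $T_Y$, equivariantly for all such $Y$. For an edge $e$ of $T_Y$ put
$$\partial_eY=\{y\in Y\mid e\subset[p(y),p(y')]\text{ for some neighbor }y'\text{ of }y\}.$$
These sets are non-empty. They depend on $p$, but only boundedly, in the following strong sense.

\begin{lemma}
\label{le:link}
Given two patterns, one can compute $D$ such that $d(\phi x,\partial_{\phi e}\phi Y)\le D$ for every commensuration $\phi$ between them and all $Y$, $e$ and $x\in\partial_eY$.
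\end{lemma}
\begin{pf}
Below, $C$ denotes various computable constants depending only on the patterns. Both patterns have the following properties.
\begin{enumerate}
\item The map $p$ is $C$-Lipschitz, and every $y\in Y$ is within $C$ of some $\partial_eY$.
\item A ball of radius $n$ in $Y$ contains at most $C(n+1)^C$ points of $\partial_eY$. Indeed, $\partial_eY$ lies in boundedly many orbits of the undistorted abelian group $V_e$.
\item If $x\in\partial_eY$ and $n\ge C$, then $p$ sends at least $2^{n/C}$ points of $B(x,n)$ to each side of $e$. Indeed, by irreducibility we can find two elements of $Q$ that map a given half-tree at $e$ onto disjoint subsets of itself.
\item $Y$ is partitioned into sequences $(y_i)_{i\in\Z}$ with $d(y_i,y_{i+1})\le C$ and $d(py_i,py_j)\ge|i-j|$. Take the sequences $qg^iy$, where $g\in Q$ is a fixed hyperbolic element, $q\in Q$, and $y$ is an orbit representative.
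\end{enumerate}
Fix $\phi$. By equivariance the distances in the lemma attain a finite maximum $\rho$, say at $Y,e,x$. By (1), $d(\phi py,p\phi y)\le C(\rho+1)$ for all $y$. Call $y\in Y$ {\it bad} if $\phi py$ and $p\phi y$ lie on opposite sides of $\phi e$.

The ball $B(\phi x,\rho-1)$ misses $\partial_{\phi e}\phi Y$, so $p$ sends it to one side of $\phi e$. If $\rho$ is large, (3) gives at least $2^{(\rho-1)/C}$ bad points in $B(x,\rho-1)$.

Follow the sequence (4) from one of them. After at most $C(\rho+1)$ steps its image is too far from $e$ for the point to be bad. So on the way it passes within $C$ of $\partial_eY\cup\phi^{-1}(\partial_{\phi e}\phi Y)$. By (2), the number of bad points in $B(x,\rho-1)$ is at most $C(\rho+1)^C$. The two estimates bound $\rho$.
\end{pf}

A {\it passage} at a vertex $v$ of $T$ is a pair of distinct edges $e,e'$ at $v$ such that either both lie on the axis of a hyperbolic member of $\cP$, or both lie in some $T_Y$ and $d(\partial_eY,\partial_{e'}Y)\le n$. We choose $n$ so that
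\begin{itemize}
\item[$(*)$] for each non-elliptic pattern subgroup, the edges at $v$ of its minimal subtree are connected by chains of passages.
\end{itemize}
To see that such an $n$ can be computed, let $Y_v$ be the set of $y\in Y$ with $v\in[p(y),p(y')]$ for a neighbor $y'$. By cofiniteness we can find $n_0$ such that every $y\in Y_v$ is within $n_0$ of $\partial_eY$ for some $e$ at $v$. A path in $Y$ that leaves $Y_v$ and returns does so through the same set $\partial_eY$. So $n=2n_0+1$ works.

\subsection{Invariant graphs}

A {\it skeleton} of a pattern is a connected cofinite $V$-graph containing $Z$ and $\cP$, each of whose vertices either has trivial stabilizer or is a flat, with $V$ acting on flats by conjugation. Given finitely many patterns, a tuple of skeleta, one for each, is {\it invariant} if every commensuration between any two of the patterns, equal or not, extends to an equivariant isomorphism of the skeleta.

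\begin{prop}
\label{pr:skeleton}
Given finitely many rigid patterns, one can compute a finite list of tuples of skeleta, at least one of which is invariant.
\end{prop}
\begin{pf}
We use induction on the greatest complexity of the groups. We add vertices and edges to $Z\cup\cP$, for all patterns at once. Sometimes an invariant set of pairs will only be known to lie in a computable finite union of orbits. We then {\it guess} it: the construction is run for each of the finitely many possibilities. At the end we use (L2) to discard the tuples containing a disconnected graph. It remains to show that all runs terminate and that the correct guesses give connected graphs.

By Lemma \ref{le:link} we may guess the set of all images, under commensurations, of the pairs $(x,e)$ with $x\in\partial_eY$. We may likewise guess the set of all images of passages, and from now on we call these images passages too. We only consider guesses that contain the original pairs, so $(*)$ always holds.

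If $T$ is free, add its edges as new vertices. If $T$ is bipartite, add the stabilizers of its abelian vertices, and let each edge of $T$ stand for the flat at its abelian end. Join the two members of each guessed pair $(x,e)$ and of each passage. Join each hyperbolic member of $\cP$ to the edges of its axis.

Since $T$ is connected, it now suffices to do the following at each vertex $v$: connect the edges at $v$, the members of $\cP$ contained in $V_v$, the components of $Z$ whose stabilizers lie in $V_v$, and any vertices added for this purpose. At an abelian vertex of a bipartite tree there is nothing to do.

\smallskip
{\it Case 1: $T$ is free.} If $V_v$ is trivial, join the finitely many edges at $v$ to each other. If it is abelian and non-trivial, join them to the flat $V_v$. Otherwise let $Z_v$ be the graph formed by the edges and passages at $v$, together with the components of $Z$ whose stabilizers lie in $V_v$. Let $\cP_v$ consist of the members of $\cP$ in $V_v$. We check that this is a rigid pattern; induction then applies.

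Suppose a finite index subgroup of $V_v$ has an abelian splitting relative to $\cP_v$ and the stabilizers of components of $Z_v$. After passing to a finite index subgroup of $V$, refine $T$ at $v$ by this splitting, attaching the edges in one component of $Z_v$ to one point. Then collapse the old edges. By $(*)$ all pattern subgroups of $V$ become elliptic, which contradicts rigidity.

Suppose next that a component of $Z_v$ has abelian or trivial stabilizer $B$. Detach the edges in this component from $v$, and attach them to a new vertex joined to $v$ by an edge with stabilizer $B$. Do this equivariantly. The new tree has no leaves, so it is minimal, and collapsing the old edges gives the same contradiction.

\smallskip
{\it Case 2: $v$ is a rigid JSJ vertex.} The incident edge groups, the members of $\cP$ in $V_v$, and the components of $Z$ whose stabilizers lie in $V_v$ form a rigid pattern. Apply induction, and identify each flat of $V_v$ with the flat of $V$ containing it.

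In Cases 1 and 2, induction is applied to orbit representatives of all these vertex patterns simultaneously. A commensuration of the original patterns restricts to commensurations of vertex patterns. We extend it over one vertex skeleton in each orbit of its domain, and over the others by equivariance.

\smallskip
{\it Case 3: $v$ is a surface vertex,} possibly all of $T$. Give the surface $S$ a hyperbolic metric with geodesic boundary, and draw the following sets in $\widetilde S$:
\begin{itemize}
\item {\it hulls}: for each component $Y$ of $Z$ whose stabilizer lies in $V_v$, the convex hull of the limit set of that stabilizer;
\item {\it lines}: the boundary lines of $\widetilde S$ and of the hulls, and the axes of the members of $\cP$ in $V_v$;
\item {\it arcs}: for each passage at $v$, the common perpendicular of its two boundary lines.
\end{itemize}
Each line determines a flat, which we add as a vertex. Each arc determines two flats, already joined. When two lines or arcs meet, join their flats. This relation is computable and cofinite. It is invariant, because it depends only on the cyclic order at infinity, and commensurations of surface vertices come from homeomorphisms of finite covers.

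The components $Y$ with hulls are hyperbolic graphs, quasi-isometrically embedded in $\widetilde S$ with computable constants. If a line lies in the hull of $Y$, join its flat to all vertices on the geodesics of $Y$ with the same endpoints. If the hull of $Y'$ lies in that of $Y$, join $y'\in Y'$ to $y\in Y$ when they are $\delta$-centers of ideal triangles with the same vertices. Here $\delta$ is fixed large enough for all the patterns. These two relations are invariant. By the Morse lemma they only involve pairs at computably bounded distance in $\widetilde S$, so we may guess them.

Now any two drawn sets that meet belong to the same component of our graph. Indeed, a drawn set that meets a hull either meets one of its boundary lines or lies inside it, and an arc inside a hull ends on boundary lines of the hull. So it remains to show that the union $U$ of the drawn sets is connected.

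Each component of the image of $U$ in $S$ contains a closed geodesic. Hence either all complementary regions of the image are discs, in which case $U$ is connected, or the image misses a two-sided simple closed curve $\gamma$ that is not null-homotopic. If $\gamma$ is parallel to the boundary, the corresponding edge of $T$ occurs in no passage. By $(*)$ it lies in no minimal subtree of a non-elliptic pattern subgroup, so it gives a splitting relative to the pattern. If $\gamma$ is not parallel to the boundary, refine $T$ along $\gamma$ and collapse the old edges. By $(*)$ this again gives such a splitting. Both contradict rigidity.
\end{pf}

\begin{theorem}
\label{th:graphs}
Given finitely many rigid patterns with $Z=\emptyset$ and $\cP\ne\emptyset$, one can compute a finite list of tuples of skeleta, including an invariant tuple, in which all vertices are flats and there are no cut vertices.
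\end{theorem}
\begin{pf}
In each skeleton from Proposition \ref{pr:skeleton}, keep only the flats. Join two of them if they were connected by a path of length at most $n$ with no flats in its interior. The other vertices have finite valence, so the new graph is cofinite. Take $n$ large enough that all graphs of the tuple are connected.

The action of $V$ on the tree of blocks and cut vertices has abelian edge stabilizers, and all members of $\cP$ are elliptic. By rigidity $V$ preserves a block. A flat outside this block would fix the cut vertex separating it from the block, contrary to malnormality.
\end{pf}

\section{Lattices with a common model}
\label{sec:lattices}

A {\it model} is a connected locally finite graph $X$, identified with its vertex set, together with a closed subgroup $H\le\mathrm{Aut}(X)$. By a {\it lattice} we mean a subgroup of $H$ which acts freely and cofinitely and is a limit group. The model is of {\it finite type} if there is $r$ such that every map $X\to X$ which agrees on each ball of radius $r$ with an element of $H$ belongs to $H$. For a lattice $\Gamma$, the compact space $\Gamma\backslash H$ has an $H$-invariant probability measure $\mu$. Since $\Gamma$ is torsion-free, all orbits of a given compact open subgroup have the same measure.

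\subsection{Abelian lattices}

We use two theorems of Kitchens and Schmidt \cite{KS}: if $F$ is a finite group, then a closed shift-invariant subgroup of $F^{\Z^n}$ (a {\it group shift}) is a shift of finite type, and its periodic points are dense.

Suppose a model has an abelian lattice $\Gamma_1$. By Lemma \ref{le:harmonic}, $H$ acts affinely on $\Gamma_1\otimes\Q$, preserving $\eta(X)$, with finitely many linear parts. The image is discrete, its translation subgroup $L$ has finite index, and the kernel $K$ is compact and open. Every lattice embeds in the image with finite index.

\begin{lemma}
\label{le:abelian}
Such a model is of finite type. For any lattice $\Gamma_2$, the elements of $H$ that conjugate a finite index subgroup of $\Gamma_1$ into $\Gamma_2$ are dense.
\end{lemma}
\begin{pf}
The group $K$ preserves each of the finite fibers of $\eta$, so it is a group shift over $\Gamma_1$. Suppose a map agrees with elements of $H$ on all large balls. Elements used on neighboring balls are congruent modulo $K$, so after composing with one element of $H$ we may assume they all lie in $K$. The map then lies in $K$, because $K$ is a shift of finite type.

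For density it suffices, by conjugating $\Gamma_2$, to approximate the identity. Let $L_0\le L$ have finite index and lie in the images of both lattices. Let $L_0$ act on $X\sqcup X$ through $\Gamma_1$ on the first copy and through $\Gamma_2$ on the second. Let $\sigma$ exchange the copies. The group $(K\times K)\rtimes\langle\sigma\rangle$ is normalized by $L_0$ and is a group shift over $L_0$. A periodic point close to $\sigma$ maps the first copy to the second by an element of $K$ which is close to $1$ and intertwines the two actions of a finite index subgroup of $L_0$.
\end{pf}

\subsection{Vertex spaces}

Now let $(H,X)$ be of finite type, with a non-abelian lattice $\Gamma$.

\begin{lemma}
\label{le:Htree}
There is an open subgroup $H_0\ge\Gamma$ of finite index in $H$ which acts with open stabilizers on a tree $T$. The $\Gamma$-tree $T$ is free or bipartite, and its non-abelian vertex groups have smaller complexity than $\Gamma$.
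\end{lemma}
\begin{pf}
If $\Gamma$ is freely decomposable, $H$ splits over a compact open subgroup by Abels' theorem \cite{Ab}, and $\Gamma$ meets the edge groups trivially. If $\Gamma$ has a non-trivial JSJ tree, $H$ acts on it through its continuous action on the Bowditch boundary. Stabilizers of abelian vertices are closed and of countable index, hence open. Any other vertex lies between two abelian ones. In both cases Lemma \ref{le:complexity} applies.

Otherwise $\Gamma$ is a closed surface group. A profinite group of homeomorphisms of the circle is finite, so the compact kernel $K$ of the action of $H$ on $\partial X$ is open. Take $H_0=K\Gamma$, acting through $\Gamma$ on the subdivided tree dual to a two-sided non-separating simple closed curve.
\end{pf}

The group $H_0$ contains the pointwise stabilizer of a ball, so it is also of finite type. Assume $H=H_0$ for the moment. Compact subgroups fix vertices of $T$, so there is an equivariant map $\rho$ from $X$ to the vertices of $T$. Fix a large $s\ge r$. For a vertex or edge $z$ of $T$, put
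$$X_z=\{x\in X\mid z\text{ lies in the subtree spanned by }\rho(B(x,s))\}.$$
Each $x$ lies in finitely many $X_z$, so $\Gamma_z$ acts cofinitely on $X_z$. We have $B(x,s)\subset X_{\rho(x)}$, and $X_u\cap X_w\subset X_e$ whenever $e$ separates $u$ from $w$. Any given $\Gamma_z$-finite set lies in $X_z$ once $s$ is large. In particular, we may assume that each $X_e$ contains a finite set whose pointwise stabilizer fixes $e$.

For an edge $e$ at $v$, the {\it branch} $X(v,e)$ is the union of the $X_w$ with $w$ beyond $e$. A path from this branch to the opposite one meets $X_e$. If elements $h_v\in H$ satisfy $h_u=h_v$ on $X_e$ for each edge $e=uv$, they define a map of $X$, which lies in $H$ by finite type. We call this {\it splicing}.

Make each $X_z$ a connected graph by joining points at distance at most a large constant. Let $H^z$ be the image of $H_z$ in its automorphism group.

\begin{lemma}
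\label{le:vertex}
Each model $(H^v,X_v)$ is of finite type.
\end{lemma}
\begin{pf}
Suppose $g:X_v\to X_v$ agrees with elements of $H_v$ on all large balls, and let $e$ be an edge at $v$. The elements used on neighboring balls centered in $X_e$ send $e$ to the same edge. Hence all elements used along $X_e$ do. By Lemma \ref{le:abelian} for $(H^e,X_e)$, the map $g$ agrees on all of $X_e$ with one element $h_e\in H_v$. Extend $g$ by $h_e$ on each branch $X(v,e)$. The result agrees with elements of $H$ on all balls of radius $r$, so it belongs to $H$, and it fixes $v$.
\end{pf}

\subsection{Making an automorphism periodic}

Call $F\subset X$ a {\it flat set} if it is a non-empty finite union of orbits of a flat of $\Gamma$. The properties (L5) hold for flat sets.

\begin{lemma}
\label{le:local}
Let $(H,X)$ be of finite type with a lattice $\Gamma$. Let $F$ be a flat set, and let $Y\subset X$ have bounded projection to $F$. Then every $h\in H$ close enough to $1$ agrees on $F$ with an element of $H$ that fixes $Y$ pointwise.
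\end{lemma}
\begin{pf}
If $\Gamma$ is abelian, $Y$ is finite and $h$ itself will do. Otherwise we use induction on complexity. We may assume $H=H_0$, and we may enlarge $F$. Let $A$ be the flat of $F$.

\smallskip
{\it Case 1: $A$ fixes a vertex $v$ and no edge.} We may assume $F\subset X_v$. Let $Y_v$ be the union of $Y\cap X_v$ and those $X_e$ for which $Y$ meets $X(v,e)$. A geodesic from $y\in X(v,e)$ to $\pi_F(y)$ meets $X_e$, and the sets $X_e$ have uniformly bounded projections. So $Y_v$ has bounded projection to $F$. By the second consequence of (L5), this also holds in $X_v$. Lemma \ref{le:vertex} and induction give $g\in H_v$ which agrees with $h$ on $F$ and fixes $Y_v$. Splice $g$ with the identity on the branches that meet $Y$.

\smallskip
{\it Case 2: $A$ is the stabilizer of an abelian vertex $a$ of a bipartite tree.} We may assume $F=X_a$. The set $Y\cap X_a$ is finite, so we may assume that $h$ fixes it. If $y\in X(a,e)$, then $\pi_F(y)\in X_e$. So $Y$ meets only finitely many branches $X(a,e)$.

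For each such $e=av$, apply the argument of Case 1 at $v$ to the flat set $X_e\subset X_v$ and to $Y\cap X(a,e)$, using only the edges at $v$ other than $e$. We get $g_e\in H$ which agrees with $h$ on $X_e$ and fixes $Y\cap X(a,e)$. Splice $h$ with these $g_e$.

\smallskip
{\it Case 3: $A$ is hyperbolic.} Choose edges $e_+,e_-$ far out on the two ends of its axis. Then $\pi_F(X_{e_\pm})$ is far from $\pi_F(Y)$, so $Y$ misses the two outer branches. Only finitely many points of $F$ lie outside these branches. We may assume that $h$ fixes these points and the edges $e_\pm$. If $T$ is free, we may also assume that $h$ fixes the finite sets $X_{e_\pm}$, and we splice $h$ on the outer branches with the identity in between.

If $T$ is bipartite, let $a_\pm$ be the abelian end of $e_\pm$. The set $Y\cup F\cup X_{e_\mp}$ has bounded projection to $X_{a_\pm}$. For $F$ and $X_{e_\mp}$ this is (L5). If $y\in Y$ projected far from where $F$ does, a geodesic from $y$ to $\pi_F(y)$ would pass near $X_{a_\pm}$. Then $\pi_F(y)$ would be near $\pi_F(X_{a_\pm})$, contrary to our choice. Case 2 now gives $g_\pm$ which agrees with $h$ on $X_{e_\pm}$ and fixes $Y\cup F\cup X_{e_\mp}$. Splice $h$ on the outer branches with $g_+g_-$ in between.
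\end{pf}

Let $\Gamma_1,\Gamma_2$ be lattices, and suppose the tree $T$ for $\Gamma_1$ is bipartite. For an abelian vertex $a$, let $L_a$ be the translation group of $(H^a,X_a)$. If $N$ is sufficiently divisible, then $NL_a$ lifts isomorphically to a subgroup $M_i(a)$ of the stabilizer of $a$ in $\Gamma_i$, for all $a$ and $i=1,2$. We regard $M_i(a)$ as a group of permutations of $X_a$. Call $h\in H$ {\it periodic at $a$} if it conjugates $M_1(a)$ to $M_2(ha)$, and {\it periodic} if this holds for all $a$. If $\Gamma_1$ is abelian, we make the same definition with the single space $X_a=X$.

\begin{lemma}
\label{le:periodic}
Given a finite set $B\subset X$, there is $N$ such that every $h\in H$ agrees on $B$ with a periodic element.
\end{lemma}
\begin{pf}
Given $R'$, there are only finitely many triples $(a,x,h|_{B(x,R')})$ with $x\in X_a$, up to the actions of $\Gamma_1$ on the source and $\Gamma_2$ on the target. By Lemma \ref{le:abelian} one value of $N$ therefore has the following property: for all $a$ and $x\in X_a$, every $h$ agrees on $B(x,R')$ with an element periodic at $a$. This proves the lemma for abelian $\Gamma_1$.

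Otherwise fix $o\in X$. Enumerate the abelian vertices $a_1,a_2,\dots$ so that $d_n=d(o,X_{a_n})$ is non-decreasing; it tends to infinity. Let $x_n$ be the projection of $o$ to $X_{a_n}$. By (L5) and its first consequence there is $R$, independent of $n$, such that
$$Y_n=B\cup B(o,d_n)\cup X_{a_1}\cup\dots\cup X_{a_{n-1}}$$
projects into $B(x_n,R)$. Here we use that each earlier $X_{a_j}$ meets $B(o,d_n)$. Apply Lemma \ref{le:local} to the set of all points projecting into $B(x,R)$, for the finitely many orbits of pairs $(a,x)$. We obtain $R'$ such that any element fixing $B(x_n,R')$ agrees on $X_{a_n}$ with one fixing $Y_n$. Choose $N$ for this $R'$.

Put $h_0=h$. Given $h_{n-1}$, choose $h'$ periodic at $a_n$ and equal to $h_{n-1}$ on $B(x_n,R')$. Choose $u\in H$ which fixes $Y_n$ and agrees with $h_{n-1}^{-1}h'$ on $X_{a_n}$. Put $h_n=h_{n-1}u$. This element is periodic at $a_1,\dots,a_n$. The sequence stabilizes on each ball and on each $X_a$, and its limit is the required element.
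\end{pf}

\subsection{Finite orbits}

\begin{theorem}
\label{th:orbits}
Let $\Gamma_1,\Gamma_2$ be lattices in a model $(H,X)$ of finite type, and let $\theta$ be a locally constant function on $\Omega=\Gamma_2\backslash H$. Then there are a non-empty finite $\Gamma_1$-set $\Sigma$ and an equivariant map $\Sigma\to\Omega$ such that $\theta$ has exactly the same distribution on $\Sigma$ as on $(\Omega,\mu)$.
\end{theorem}
\begin{pf}
The {\it state} of $h$ on $Y\subset X$ is the $\Gamma_2$-orbit of the map $h|_Y$. We may assume that $\theta$ is the state on a non-empty finite set $B$. Its level sets are the orbits of the pointwise stabilizer of $B$, so it is uniformly distributed.

An open subgroup has finitely many orbits on $\Omega$. They have rational measures, and each is a quotient of that subgroup by its intersection with a conjugate of $\Gamma_2$. Solutions on the separate orbits combine by taking disjoint copies. So we may assume $H=H_0$ when $\Gamma_1$ is non-abelian.

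Suppose $\Gamma_1$ is abelian or $T$ is bipartite, and apply Lemma \ref{le:periodic}. After conjugating $\Gamma_2$ by a periodic element, the periodic elements form a closed subgroup $H'$ containing both lattices. Every state on $B$ occurs in $H'$, so $\theta$ has the same uniform distribution on $\Gamma_2\backslash H'$. The restriction of a periodic element to $X_a$ is determined by its restriction to a fixed finite subset. Thus the state on $X_a$ is a locally constant function on $\Gamma_2\backslash H'$. If $\Gamma_1$ is abelian, this space is finite, and we take it for $\Sigma$.

We continue by induction on the complexity of $\Gamma_1$, putting $H'=H$ if $T$ is free. In both cases the state on each $X_e$ is locally constant on $\Gamma_2\backslash H'$. Let $\Omega_e$ be its finite set of values.

The vertex models for $H'$ are still of finite type. For abelian vertex groups this is Lemma \ref{le:abelian}. For the others the proof of Lemma \ref{le:vertex} applies, since the element of $H$ built there agrees on each $X_a$ with an element of $H'$. Apply induction to these models, on each orbit of $H'_v$ in $\Gamma_2\backslash H'$. We get a finite $(\Gamma_1)_v$-set $\Sigma_v$, mapping equivariantly to the states on $X_v$, which induces the Haar distribution on $\Omega_e$ for representatives of the edges at $v$. By invariance it does so for all edges at $v$. We may assume that $B$ lies in some $X_{v_0}$, and at $v_0$ we also require the correct distribution of $\theta$.

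Do this for orbit representatives $v$, and apply Lemma \ref{le:glue} to get $\Sigma$. A point of $\Sigma$ gives states on all $X_v$ which agree on all $X_e$. Choose representatives of these states, working outwards from $v_0$, so that they agree as maps on the $X_e$. Splicing gives an element of $H$, unique up to left multiplication by $\Gamma_2$. This defines the required map $\Sigma\to\Omega$.
\end{pf}

If $\Gamma_2h$ lies in the image of $\Sigma$, then conjugation by $h$ is a commensuration $\Gamma_1\to\Gamma_2$.

\section{Commensurability criteria}
\label{sec:criteria}

Let $G_1,G_2$ be one-ended limit groups, neither abelian nor closed surface groups, with JSJ trees $T_1,T_2$. By (L1) we can pass effectively to finite index subgroups in which all surface vertices are orientable and of positive genus. We assume this has been done.

\subsection{Couplings}

The letters $v,e$ now denote vertices and edges of the finite graph $G_1\backslash T_1\sqcup G_2\backslash T_2$, with groups $G_v,G_e$. Put $W_e=G_e\otimes\Q$. Since edge groups are abelian, the stabilizers of all lifts of $e$ are canonically identified. Determinants are always taken with respect to the integral lattices.

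A {\it local commensuration} $v\to v'$ is a commensuration $G_v\to G_{v'}$ together with an equivariant bijection between the sets of edges at the corresponding vertices of the trees. If it sends a lift of $e$ to a lift of $e'$, it induces there a linear isomorphism $W_e\to W_{e'}$, which we call an {\it edge map} $e\to e'$.

Let $\cE$ be a finite groupoid whose objects are all the edges $e$, and whose morphisms $e\to e'$ are linear isomorphisms $W_e\to W_{e'}$. An {\it $\cE$-commensuration} is a local commensuration all of whose edge maps lie in $\cE$. We call $\cE$ a {\it coupling} if
\begin{enumerate}
\item some morphism joins an edge of $G_1$ to an edge of $G_2$;
\item every morphism $e\to e'$ {\it extends at both ends}: it is an edge map of an $\cE$-commensuration between the abelian ends of $e$ and $e'$, and of one between their non-abelian ends.
\end{enumerate}

The connected components of $\cE$ are {\it colors}. Since $\cE$ is finite, we can choose rational volumes on the spaces $W_e$ which all morphisms preserve. Let $m(e)$ be the covolume of $G_e$. Let $m_\kappa(v)$ be the sum of $m(e)$ over the edges of color $\kappa$ at $v$. If the domain and image of an $\cE$-commensuration $v\to v'$ have indices $d$ and $d'$, then adding up the covolumes of the matched edge groups gives
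\begin{equation}
\label{eq:mass}
d\,m_\kappa(v)=d'\,m_\kappa(v').
\end{equation}

A {\it mixture} at $v$ is a finite family of $\cE$-commensurations with source $v$, with rational probabilities. For each $e$ at $v$ it defines a random morphism with source $e$. Choose a member of the family, then a uniformly random coset $Dg$ of its domain $D$ in $G_v$, and take the edge map at $g\tilde e$, where $\tilde e$ is a fixed lift. A mixture with target $v'$ is {\it uniform} if, for every $e$ at $v$, each morphism $e\to e'$ with $e'$ at $v'$ has probability proportional to $m(e')$.

\subsection{Local conditions}

\begin{prop}
\label{pr:local}
\begin{enumerate}
\item The edge maps of local commensurations between rigid vertices lie in a computable finite set.
\item Given a finite groupoid $\cE$, one can decide whether a morphism extends at a given end.
\item If $\cE$ is a coupling and there is an $\cE$-commensuration $v\to v'$, then there is a uniform mixture from $v$ to $v'$.
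\end{enumerate}
\end{prop}
\begin{pf}
Local commensurations preserve the three kinds of vertices, which we treat in turn.

\smallskip
{\it Rigid vertices.} Apply Theorem \ref{th:graphs} to the patterns formed by the incident edge groups and the non-cyclic flats. Consider one tuple $(K_v)$ from the list. Let $X_v$ be the set of oriented edges of $K_v$, on which $G_v$ acts freely and cofinitely. Join each oriented edge to its reverse. Also join two edges with the same origin if they lie on a common circuit of length at most $n$. By (L4) the graph $X_v$ is locally finite. It is computable by (L2), since the circuits of given length through an edge are the finitely many solutions of finitely many systems of equations and inequations.

As $K_v$ has no cut vertex, we can choose one $n$ for the tuple so that the edges with any given origin $A$ span a connected graph. An isomorphism $K_v\to K_{v'}$ then has a linear part at each flat $A$, by Lemma \ref{le:harmonic}, and these lie in a computable finite set. For the invariant tuple they include all edge maps. This proves (1).

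Let $I(v,v')$ be the set of isomorphisms $K_v\to K_{v'}$ which match the incident edge groups and whose linear parts at these groups lie in $\cE$. Put $H=I(v,v)$. The model $(H,X_v)$ is of finite type. Indeed, $G_v$ is finitely presented, so filling the short loops of $X_v$ gives a simply connected complex. A map agreeing with elements of $H$ on large balls is a covering of this complex, hence an automorphism. It preserves both kinds of adjacency, so it comes from an automorphism of $K_v$. The other conditions defining $H$ are local, by Lemma \ref{le:harmonic}.

If $I(v,v')$ is non-empty, it is a coset of $H$, and both $G_v$ and $G_{v'}$ become lattices. For $e$ at $v$, record the morphism induced by $h\in I(v,v')$ at the fixed lift $\tilde e$. This is a locally constant function on $G_{v'}\backslash I(v,v')$. Its level set for $\alpha:e\to e'$, if non-empty, is one orbit of the open subgroup $H^0$ which fixes $\tilde e$ with trivial linear part. The measure of this orbit is the covolume of $h^{-1}G_{e'}h$ in $H^0$. Since $H^0$ acts on $W_e$ by translations with compact open kernel, this covolume is proportional to $|\det\alpha|^{-1}=m(e')/m(e)$.

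Apply Theorem \ref{th:orbits} to these functions, for all $e$ at $v$ together. The orbits of $\Sigma$, weighted by their sizes, give a mixture. In it, each morphism $e\to e'$ induced by a member of $I(v,v')$ has probability proportional to $m(e')$. For a coupling and the invariant tuple, all morphisms from edges at $v$ to edges at $v'$ are so induced. This proves (3).

We have also shown that a morphism extends if and only if, for some tuple in the list, it is induced by a member of $I(v,v')$. The first condition can be confirmed by enumerating commensurations. The failure of the second can be confirmed on a finite ball, by K\"onig's lemma: after composing with $G_{v'}$, a base point of $X_v$ has finitely many possible images, and all requirements are local. This proves (2).

\smallskip
{\it Surface vertices.} An orientation of $e$ is a choice of generator of $G_e$. The orbits of $\cE$ on oriented edges are {\it oriented colors}. A morphism is determined by its effect on orientations, since it preserves length. For an oriented surface vertex $S$, let $\ell_\kappa(S)$ be the sum of $m(e)$ over the boundary components whose induced orientation has oriented color $\kappa$. An $\cE$-commensuration comes from a homeomorphism of finite covers. If it takes $S$ to $S'$ preserving orientation, then as in (\ref{eq:mass}) we have
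\begin{equation}
\label{eq:surface}
\ell_\kappa(S)/\chi(S)=\ell_\kappa(S')/\chi(S')\qquad\text{for all }\kappa.
\end{equation}

Conversely, assume (\ref{eq:surface}). Choose $N$ to be an integer multiple of every $m(e)$, then a sufficiently divisible $d$, and put $d'=d\chi(S)/\chi(S')$. For boundary components $e$ of $S$ and $e'$ of $S'$ of the same oriented color $\kappa$, take
$$\frac{d\,m(e)\,m(e')}{N\,\ell_\kappa(S')}$$
circles, covering $e$ with degree $N/m(e)$ and $e'$ with degree $N/m(e')$. The total degree over each $e$ is $d$. By (\ref{eq:surface}), that over each $e'$ is $d'$. We may assume that $d$, $d'$ and the number of circles are even.

By \cite[Lemma 3.2]{Ne}, a degree $d$ cover of the boundary of an orientable surface $S$ of positive genus extends to a connected cover of $S$ whenever its number of components has the parity of $d\chi(S)$. So we get covers of $S$ and $S'$ with equal Euler characteristics, both bounded by our circles. An orientation-preserving homeomorphism between them which matches the circles is an $\cE$-commensuration. It sends $e$ to $e'$ with probability $m(e')/\ell_\kappa(S')$.

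Thus a morphism extends exactly when (\ref{eq:surface}) holds for the orientations it matches, which proves (2). For (3), fix an orientation of $S$. If (\ref{eq:surface}) holds for only one orientation of $S'$, all morphisms of the coupling match that orientation, and we use the commensuration just built. If it holds for both, they have the same numbers $\ell_\kappa$, and we use each with probability $1/2$.

\smallskip
{\it Abelian vertices.} Let $A,A'$ be the vertex groups and $\varphi:A\otimes\Q\to A'\otimes\Q$ a linear isomorphism. If $A_0\le A$ is a small enough finite index subgroup, the lifts of $e$ at the vertex form
\begin{equation}
\label{eq:count}
[A:A_0]\big/[G_e:A_0\cap W_e]
\end{equation}
orbits under $A_0$. Also $[A':\varphi A_0]=|\det\varphi|\,[A:A_0]$.

Join $e$ at $v$ to $e'$ at $v'$ if $\varphi|_{W_e}$ is a morphism $e\to e'$. Since $\cE$ is a groupoid, the components of this bipartite graph are complete bipartite; call them {\it blocks}. By (\ref{eq:count}), $\varphi$ comes from an $\cE$-commensuration if and only if every block satisfies
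\begin{equation}
\label{eq:block}
\sum_e m(e)=|\det\varphi|\sum_{e'}m(e').
\end{equation}
In that case the orbits of lifts in a block can be matched by any bijection. There are finitely many possibilities for $\varphi$ on the span of the $W_e$, and each determines $|\det\varphi|$ by (\ref{eq:block}). If the span is proper, an extension can have any non-zero determinant. This proves (2).

For (3), choose uniformly among the restrictions to this span which come from $\cE$-commensurations, fixing one $\varphi$ for each. Then choose the bijections uniformly. Given $\varphi$, an edge $e$ is matched with $e'$ in its block with probability $m(e')/M$, where $M=\sum_{e'}m(e')$ over the block. The $\cE$-commensurations $v'\to v'$ permute the restrictions transitively. They have $|\det|=1$ by (\ref{eq:mass}), so they preserve $M$ by (\ref{eq:block}). Hence all possible maps $\varphi|_{W_e}$ are equally likely and have the same $M$. In a coupling every morphism occurs, so the mixture is uniform.
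\end{pf}

\subsection{One-ended groups}

\begin{prop}
\label{pr:sufficient}
If there is a coupling, then $G_1$ and $G_2$ are commensurable.
\end{prop}
\begin{pf}
The quotient graphs are connected, so every vertex $v$ of $G_1$ has an $\cE$-commensuration to some vertex $v'$ of $G_2$. Choose among these targets with probability proportional to $m_\kappa(v')$, where $\kappa$ is a color present at $v$. By (\ref{eq:mass}) the choice of $\kappa$ does not matter. Combine the uniform mixtures of Proposition \ref{pr:local} with these probabilities. Now each morphism from $e$ to an edge $e'$ of $G_2$ has probability proportional to $m(e')$. This distribution is the same at both ends of $e$.

Let $\Omega_e$ be the set of these morphisms, with trivial $G_e$-action. Let $\Sigma_v$ be a union of copies of the coset spaces of the domains in the mixture, with total sizes proportional to their probabilities. Apply Lemma \ref{le:glue}, and let $G_0\le G_1$ be the stabilizer of a point of $\Sigma$. This point gives, at each vertex of $G_0\backslash T_1$, a local commensuration to a vertex of $G_2$ defined on the whole vertex group. The edge maps agree at the two ends of each edge. These data form a finite covering of the graph of groups $G_2\backslash T_2$ in the sense of \cite{Ba}. So $G_0$ embeds in $G_2$ with finite index.
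\end{pf}

For the converse, the edge maps of all global commensurations form a groupoid which satisfies (1) and (2). It may be infinite, because curves between surface vertices can be stretched. We correct this by rescaling.

Call an abelian vertex $A$, and its edges, {\it elastic} if all its neighbors are surface vertices, and either $A$ is cyclic or the spaces $W_e$ do not span $A\otimes\Q$. At any abelian vertex, for a line $W=W_e$, let $u_W\in W$ be the sum of coherently oriented generators of the groups $G_{e'}$ with $W_{e'}=W$. It is defined up to sign. Write a generator of $G_e$ as $\theta_eu_W$ with $\theta_e>0$.

Let $\varphi$ be the linear map of a local commensuration at an abelian vertex. Summing (\ref{eq:count}) over the edges with a given space $W$ shows that $\varphi|_W$ determines $|\det\varphi|$. For a line $W$ with image $W'$ it gives
\begin{equation}
\label{eq:line}
\varphi(u_W)=\pm|\det\varphi|\,u_{W'}.
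\end{equation}

\begin{lemma}
\label{le:finite}
On non-elastic edges, the edge maps of commensurations $G_i\to G_j$ lie in a computable finite set.
\end{lemma}
\begin{pf}
For edges at rigid vertices this is Proposition \ref{pr:local}(1). For the others, by (\ref{eq:line}), it suffices to list the possible values of $t=|\det\varphi|$. If $A$ has a rigid neighbor, $t$ is determined by the edge map there. Otherwise $A$ has rank $n\ge2$ and the vectors $u_W$ span. Then (\ref{eq:line}) leaves finitely many possibilities for $\varphi/t$, and $|\det(\varphi/t)|=t^{1-n}$.
\end{pf}

A {\it candidate} is a groupoid $\cE$ whose morphisms are maps from Lemma \ref{le:finite} between non-elastic edges, and maps $u_W\mapsto\pm u_{W'}$ between elastic edges. There are finitely many candidates. Given positive rational numbers $q(A)$ at the elastic vertices, obtain $\cE^q$ by multiplying each morphism from an edge at $A$ to an edge at $A'$ by $q(A)/q(A')$. This is a finite groupoid, and on elastic edges we may take
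\begin{equation}
\label{eq:q}
m(e)=q(A)\,\theta_e.
\end{equation}

Whether a morphism of $\cE^q$ extends at an elastic vertex does not depend on $q$. Indeed, by (\ref{eq:line}) an extension must have $|\det\varphi|=q(A)/q(A')$, and then (\ref{eq:block}) reads $\sum\theta_e=\sum\theta_{e'}$. When $q$ changes, both $\det\varphi$ and the restriction of $\varphi$ to the span of the $W_e$ must be multiplied by the same factor. This is possible because $A$ is cyclic or the span is proper.

\begin{prop}
\label{pr:necessary}
If $G_1$ and $G_2$ are commensurable, then $\cE^q$ is a coupling for some candidate $\cE$ and some $q$.
\end{prop}
\begin{pf}
Let $\cE$ consist of the edge maps of all commensurations $G_i\to G_j$, $i,j\in\{1,2\}$, divided by $|\det\varphi|$ on elastic edges. By (\ref{eq:line}) and Lemma \ref{le:finite} it is a candidate. For every $q$, morphisms of $\cE^q$ extend at rigid and non-elastic abelian vertices, where nothing was changed. They also extend at elastic vertices. Indeed, by (\ref{eq:count}) the fraction of orbits with a given line $W$ which lie over $e$ is $\theta_e$. So a commensuration gives $\sum\theta_e=\sum\theta_{e'}$ in each block, and we can rescale its $\varphi$ as above.

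It remains to arrange (\ref{eq:surface}) whenever a commensuration takes a lift of the oriented surface $S$ to a lift of $S'$. For non-elastic oriented colors this holds already, since that commensuration preserves their lengths.

Let $f:G_i\to G_j$ be a commensuration whose domain $G_0$ has index $d$. The {\it degree} of a vertex or edge of $G_0\backslash T_i$ is the index of its group in the corresponding group of $G_i$. For elastic vertices $A,A'$, let $d\,P_f(A,A')$ be the total degree of the vertices over $A$ which $f$ sends over $A'$. Define $Q_f(S,S')$ in the same way for oriented surface vertices. Both matrices are stochastic. Counting Euler characteristics shows that $Q_f$ carries the row vector $\nu(S)=\chi(S)/\chi(G_i)$ to the corresponding vector for $G_j$.

For an elastic oriented color $\kappa$, let $L_\kappa(A,S)$ be the sum of $\theta_e$ over the edges from $A$ to $S$ whose boundary orientation has color $\kappa$. We claim that
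\begin{equation}
\label{eq:intertwine}
L_\kappa Q_f=P_fL_\kappa.
\end{equation}
Give an edge of $G_0\backslash T_i$ over $e$ the length $\theta_e$ times its degree. Consider the total length of the oriented edges of color $\kappa$ whose abelian end lies over $A$ and whose oriented surface end is sent over $S'$. Grouping them by surface ends gives $d\,(L_\kappa Q_f)(A,S')$.

Now consider an abelian end of degree $b$, with $t=|\det\varphi|$. Its degree over $G_j$ is $tb$. So its edges sent over $e'$ have total length $tb\,\theta_{e'}$ as measured from $G_j$. By (\ref{eq:line}) their length as measured from $G_i$ is $b\,\theta_{e'}$. Grouping by abelian ends therefore gives $d\,(P_fL_\kappa)(A,S')$, and the claim follows.

Call two elastic vertices, or two oriented surfaces, equivalent if some commensuration relates them. For each $i$ choose finitely many commensurations with source $G_i$ which realize all such relations. Average their matrices with positive rational weights, giving total weight $1/2$ to each target group. We obtain stochastic matrices $P,Q$, indexed by the elastic vertices and the oriented surfaces of both groups. They are block diagonal, with one irreducible block for each equivalence class. Moreover $L_\kappa Q=PL_\kappa$ and $\nu Q=\nu$.

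By the Perron--Frobenius theorem there is a positive rational vector $q_0$ with $q_0P=q_0$. Then $q_0L_\kappa$ is fixed by $Q$, so on each class it is proportional to $\nu$. Put $q(A)=|\chi(G_i)|\,q_0(A)$ for $A$ in $G_i$. By (\ref{eq:q}), $\ell_\kappa(S)=(qL_\kappa)(S)$, and this is proportional to $\chi(S)$ on each class. That is (\ref{eq:surface}).
\end{pf}

\begin{theorem}
\label{th:criterion}
Let $G_1,G_2$ be one-ended limit groups as at the beginning of this section. They are commensurable if and only if they admit a coupling. This condition is decidable.
\end{theorem}
\begin{pf}
The equivalence is given by Propositions \ref{pr:sufficient} and \ref{pr:necessary}. They also show that it is enough to decide, for each of the finitely many candidates $\cE$, whether some $\cE^q$ is a coupling. Extension at rigid and abelian vertices does not depend on $q$, and is decidable by Proposition \ref{pr:local}(2). By (\ref{eq:surface}) and (\ref{eq:q}), extension at surface vertices is a finite system of rational linear equations in $q$. Linear programming decides whether it has a positive rational solution.
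\end{pf}

\section{The commensurability problem}

Let $G$ be a freely decomposable limit group. Let $\mathcal R(G)$ be the set of ranks of the non-cyclic abelian factors in its Grushko decomposition. For a commensurability class $c$ of one-ended non-abelian groups, let $\chi_c(G)$ be the sum of the Euler characteristics of the factors in $c$. The following is a version of Whyte's observation \cite{Wh}.

\begin{prop}
\label{pr:free}
Freely decomposable limit groups $G,G'$ are commensurable if and only if $\mathcal R(G)=\mathcal R(G')$ and $\chi_c(G)/\chi(G)=\chi_c(G')/\chi(G')$ for every $c$.
\end{prop}
\begin{pf}
By Kurosh's theorem these data do not change on passing to a finite index subgroup. Suppose they agree. Write $G=B_1*B_2$ non-trivially. The kernel of a map to $\Z/2$ which is non-trivial on both factors has a free factor $\Z$. So we may assume that both groups have such a factor. Passing to cyclic covers, we may also assume $\chi(G)=\chi(G')$.

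For each class $c$ that occurs, choose a group $K_c$ which embeds with finite index in all factors of $G$ and $G'$ in that class. We define actions of $G$ and $G'$ on $d$ points, for a large and sufficiently divisible $d$, one free factor at a time. Each factor in $c$ acts with all stabilizers isomorphic to $K_c$. For $n\in\mathcal R(G)$, the factors $\Z^n$ act with the same total number of orbits for both groups. The factors $\Z$ act by $d$-cycles, so both actions are transitive.

Each of the two point stabilizers has $d\chi_c(G)/\chi(K_c)$ factors $K_c$, and they have equally many factors $\Z^n$ for $n\ge2$. Their Euler characteristics agree, so their free ranks agree too. Hence they are isomorphic.
\end{pf}

\begin{theorem}
\label{th:main}
There is an algorithm which, given finite presentations of two fully residually free groups, decides whether they are commensurable. If they are, it finds an isomorphism between subgroups of finite index.
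\end{theorem}
\begin{pf}
A limit group commensurable with an abelian group is abelian, and then the rank decides. Otherwise compute the Grushko decompositions. A one-ended group is not commensurable with a freely decomposable one.

For one-ended groups compute the JSJ trees. The groups with trivial tree are the closed hyperbolic surface groups, which form one class. The others are handled by Theorem \ref{th:criterion}.

For freely decomposable groups we can now sort the one-ended factors into commensurability classes. Euler characteristics are computed recursively from Grushko and JSJ decompositions, by Lemma \ref{le:complexity}. Then Proposition \ref{pr:free} applies. When the answer is positive, an isomorphism is found by enumeration.
\end{pf}

\begin{cor}
There is a computable function $b$ such that any two commensurable limit groups with presentations of length at most $n$ have isomorphic subgroups of index at most $b(n)$.
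\end{cor}
\begin{pf}
By \cite{Da2} one can decide whether a word dies under all homomorphisms from a finitely presented group to a free group. From any finite presentation one can also compute finitely many limit quotients through which all such homomorphisms factor \cite{KM}. If the presented group is a limit group, it is isomorphic to one of these quotients. So we can compute a finite list of limit groups which includes all those with presentations of length at most $n$. Run the algorithm on all pairs from this list.
\end{pf}

\begin{cor}
Commensurability is decidable for finitely presented groups which are virtually fully residually free.
\end{cor}
\begin{pf}
The finite presentations of limit groups can be enumerated \cite{GW}. So a search finds a limit subgroup of finite index in each of the two groups, and Theorem \ref{th:main} applies.
\end{pf}

\end{document}
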